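\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{natbib}
\usepackage{hyperref}
\bibpunct{(}{)}{;}{a}{,}{,}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}

\newcommand{\CC}{{\bf C}}
\newcommand{\DD}{{\bf D}}
\newcommand{\E}{{\bf E}}
\newcommand{\bP}{{\bf P}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\CH}{{\mathcal H}}
\newcommand{\CV}{{\mathcal V}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\one}[1]{{\bf 1}(#1)}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\re}{Re}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}

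\begin{document}

\title{How are the complementary components of planar Brownian motion distributed?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Run a Brownian motion in $\CC$ for unit time, and let $A(1),A(2),\dots$ be the bounded components of the complement of its path. We count the components of size at least $x$ and of prescribed shape with an almost sure error of at most $x^{-1-o(1)}$, essentially the square root of their number. The main term involves only the SLE$_{8/3}$ loop measure and one random analytic function. In particular, when the components are ordered by logarithmic capacity, the first $n$ shapes follow the SLE$_{8/3}$ loop law up to an error $n^{-1/2+o(1)}$. We also show that $\sum_i\diam(A(i))^s$ continues analytically to $\{\re s>1\}-(1,2]$ and has the line $\re s=1$ as a natural boundary, so the exponent in the counting error cannot be improved.
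\end{abstract}

\tableofcontents

\section{Introduction}

Let $W$ be a planar Brownian motion with $W(0)=0$, and let $A(1),A(2),\dots$ be the bounded components of $\CC-W([0,1])$. We ask how many of the $A(i)$ have a given size and a given shape. We will answer this question up to an error which is essentially the square root of the number of components involved, and show that no smaller power is possible.

Let $\CH$ be the set of bounded simply connected domains $H$, with the $\sigma$-algebra generated by the events $\{K\subset H\}$ for $K$ compact. Write $\cp H$ for the logarithmic capacity of $\ol H$, so that $\frac14\diam H\le\cp H\le\diam H$. Every $H$ can be written as $z+\la S$, where $z$ is its centroid and $\la=\cp H$. We call $S$ the {\bf shape} of $H$. A {\bf weight} is a bounded measurable real function of the shape. A {\bf size} is a measurable, translation invariant function $\ell$ on $\CH$ which lies between the in-radius and the diameter and satisfies $\ell(\la H)=\la\ell(H)$ for $\la>0$. The in-radius, the out-radius, the diameter, the capacity and the square root of the area are all sizes.

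\citet[Theorem 1]{werner08} proved that there is a measure $\mu$ on simple loops, unique up to a constant factor, with the following two properties. Every conformal map between two planar domains carries the restriction of $\mu$ to the loops in the first domain to its restriction to the loops in the second, and the loops in the unit disk of diameter at least $1/4$ have positive finite mass. This is the SLE$_{8/3}$ loop measure. We identify a loop with its interior. By translation and scale invariance we can normalize $\mu$ so that
\begin{equation}\label{eq:mu}
\mu(dH)=dz\,\la^{-3}d\la\,\Q(dS)
\end{equation}
for a probability measure $\Q$ on shapes. Our main result is the following.

\begin{Theorem}\label{thm:count}
There is a random analytic function $\Phi$ on the unit disk, determined by $W([0,1])$, with the following property. For every size $\ell$ and every weight $w$, almost surely, for all $b\in(0,1)$,
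\begin{equation}\label{eq:count}
\sum_{i\,:\,\ell(A(i))\ge x}w(A(i))=\int_0^b\Phi(a)\,\Q[w\,\ell^{2-a}]\,\frac{x^{a-2}}{2-a}\,da+O(x^{b-2})\qquad\text{as }x\to0.
\end{equation}
Moreover $\Phi(0)=0$, and $\Phi'(0)$ is a positive deterministic constant.
\end{Theorem}

For $w=1$ the integral is asymptotic to $\frac12\Phi'(0)\Q[\ell^2]\,x^{-2}|\log x|^{-2}$, and the Taylor series of the integrand at $a=0$ gives a complete expansion in powers of $1/|\log x|$. Since $b$ may be taken close to $1$, the error is at most $x^{-1-o(1)}$. When $\ell=\cp$ we have $\ell=1$ on shapes, and the weight separates from the random function $\Phi$.

\begin{Corollary}\label{cor:shape}
Order the components by decreasing capacity. For every weight $w$ and every $\eta>0$, almost surely
\[
\frac1n\sum_{i=1}^nw(A(i))=\Q[w]+O(n^{-1/2+\eta}).
\]
\end{Corollary}

The choice of capacity matters. For a general size, \eqref{eq:count} shows that the average of $w$ over the components of size at least $x$ is
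\[
\Q_\ell[w]-\frac{2\operatorname{Cov}_{\Q_\ell}(w,\log\ell)}{|\log x|}+O(|\log x|^{-2}),\qquad\text{where } d\Q_\ell=\frac{\ell^2\,d\Q}{\Q[\ell^2]}.
\]
Thus some weight has a logarithmic bias unless $\ell$ is $\mu$-a.e.\ a constant multiple of the capacity.

Our second theorem concerns the series $\zeta(s)=\sum_i\ell(A(i))^s$, which converges absolutely for $\re s\ge2$. Let $\Omega=\{\re s>1\}-(1,2]$.

\begin{Theorem}\label{thm:zeta}
For every size $\ell$, the following hold almost surely.
\begin{itemize}
\item[(i)] The function $\zeta$ continues analytically to $\Omega$, and $\zeta(s)+\Q[\ell^s]\,\Phi(2-s)\log(s-2)$ extends analytically to $\{|s-2|<1\}$.
\item[(ii)] The function $\zeta$ cannot be continued analytically across any point of the line $\re s=1$.
\end{itemize}
\end{Theorem}

Part (ii) shows that the exponent in \eqref{eq:count} is optimal for $w=1$. Indeed, suppose the number $\mathcal N(x)$ of components of size at least $x$ were $\int x^{a-2}g(da)+O(x^{-\sigma})$ for some $\sigma<1$ and some finite signed measure $g$ on $[0,2]$. Then $\zeta(s)=s\int_0^\infty\mathcal N(x)x^{s-1}dx$ would continue to all non-real $s$ with $\re s>\sigma$.

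The components $A(i)$ have a long history. \citet{mountford} and \citet{legall91} counted them by area, and Le Gall proved that the number with area at least $\ep$ is asymptotic to $2\pi\ep^{-1}|\log\ep|^{-2}$. Comparison with \eqref{eq:count} gives $\Phi'(0)=\pi/\Q[\text{area}]$. \citet{werner94} proved that the empirical law of the shapes, ordered by area, converges, and he later related the limit to $\mu$ \citep{werner08}. \citet*{hnps} showed, for the in-radius and the out-radius, that $\sum_i\ell(A(i))^2|\log\ell(A(i))|^\theta$ is finite exactly when $\theta<1$. Recently \citet{guillaume} obtained the analogue of Le Gall's theorem for the in-radius. These results concern the leading order, and to our knowledge no error term saving a power of $x$ was known. The closest precedent for an expansion to all logarithmic orders is the one of \citet{legall90} for the area of the Wiener sausage.

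Theorem \ref{thm:zeta} is motivated by Bishop's question whether $\zeta(2)<\infty$, which was answered by \citet{hnps}. Their threshold $\theta=1$ reflects the singularity $(s-2)\log(s-2)$ in part (i). Zeta functions of the gaps of random subsets of the line were studied by \citet{hl}.

Theorem \ref{thm:count} and Theorem \ref{thm:zeta}(i) will follow from an estimate at a single scale. Let $\tau$ be an exponential random variable of mean one, independent of $W$, and let $\wt A(i)$ be the bounded components of $\CC-W([0,\tau])$.

\begin{Proposition}\label{prop:scale}
There is a random analytic function $\wt\Phi$ on the unit disk, with $\wt\Phi(0)=0$ and $\wt\Phi'(0)$ a positive constant times $\tau$, such that the following holds. Let $b\in(0,1)$, $m\ge1$ and $\ep\in(0,1]$. Let $f$ be a bounded, measurable, translation invariant function on $\CH$ which vanishes unless $\ep/4\le\diam H\le\ep/2$, and put
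\[
\mathcal E_b(f)=\sum_if(\wt A(i))-\int_0^b\wt\Phi(a)\int_0^\infty\Q[f(\la S)]\,\la^{a-3}\,d\la\,da.
\]
Then the $L^m$ norm of $\mathcal E_b(f)$ is at most $C_{b,m}\,\ep^{b-2}\sup|f|$.
\end{Proposition}

The proof of Proposition \ref{prop:scale} has three parts. First, the visits of $W$ to a small disk can be grouped, up to a polynomially small error, into independent ``runs''. If a local functional of the path has mean zero given the number of runs, then its integral over the plane has square-root cancellation. Second, a functional which counts components differs from a superposition of Laguerre polynomials in the number of visits by such a mean zero functional. Each of these polynomials is multiplied, on average, by a power when the scale changes. These two parts are in Section \ref{sec:local}. Third, conformal invariance identifies the coefficients of the superposition, which is done in Section \ref{sec:shape}. Theorem \ref{thm:zeta}(ii) is proved in Section \ref{sec:boundary} by resampling the path in many small disks.

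The decomposition into runs is an instance of the splitting technique of \citet{nummelin}, and the branching structure of crossing numbers is the classical one behind the Ray--Knight theorems. Laguerre polynomials are well known in the renormalization of occupation fields. See in particular \citet*{jlq}, who use them to expand the multiplicative chaos of a loop soup. The function $M$ of Lemma \ref{lem:M} is, for negative arguments, an analogue of the total mass of the thick point measures of \citet*{bbk} and \citet{jego}. We use it for positive arguments, and need no results about those measures.

{\bf Notation.} The open disk of center $z$ and radius $r$ is $B(z,r)$, and we put $B(r)=B(0,r)$ and $\DD=B(1)$. The $L^m$ norm of a random variable is $\|\cdot\|_m$. For $\ep\in(0,1]$ we put $L=1+\log(1/\ep)$. We write $X\preceq Y$ if $X\le CY$, and $X\asymp Y$ if also $Y\preceq X$. Constants may depend on fixed exponents such as $b,m,q,\eta$, but not on the scale or on the functional under consideration.

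We close the introduction by deriving the consequences of Proposition \ref{prop:scale}. It is enough to prove both theorems for $W([0,\tau])$ and $\wt\Phi$. Indeed, $\tau^{-1/2}W(\tau\,\cdot)$ is a Brownian motion on $[0,1]$, and the statements transfer to it with $\Phi(a)=\tau^{(a-2)/2}\wt\Phi(a)$. This function is determined by the rescaled path, because \eqref{eq:count} determines its Taylor coefficients.

\begin{proof}[Proof of Theorem \ref{thm:count} and Corollary \ref{cor:shape} from Proposition \ref{prop:scale}]
We may assume $w\ge0$. Fix $b<b'<1$, and let $f_x=w\,\one{\ell\ge x,\ \diam\le1/2}$. Since $\ell\le\diam$, a dyadic decomposition of the diameter gives $\|\mathcal E_{b'}(f_x)\|_m\preceq x^{b'-2}$ for every $m$. By the Borel--Cantelli lemma, a.s.\ $\mathcal E_{b'}(f_{1/j})=O(j^{2-b})$.

Only finitely many components have diameter above $1/2$, so removing the restriction on the diameter changes both the sum and the integral by $O(1)$. The integral over $\la$ then equals $\Q[w\ell^{2-a}]x^{a-2}/(2-a)$, and the range $a\in[b,b']$ contributes $O(x^{b-2})$. This proves \eqref{eq:count} for $x=1/j$. The left side of \eqref{eq:count} is monotone in $x$, and the main term varies by $O(j)$ between $1/(j+1)$ and $1/j$. Hence \eqref{eq:count} holds for all $x$.

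For the corollary take $\ell=\cp$ and $x=\cp A(n)$. With $w=1$, \eqref{eq:count} shows that $x^{-1}=n^{1/2+o(1)}$, and that $O(x^{b-2})$ components have capacity exactly $x$. With $w-\Q[w]$ in place of $w$, the main term vanishes. Now take $b$ close to $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:zeta}(i) from Proposition \ref{prop:scale}]
For $k\ge0$ let $f_{k,s}=\ell^s\,\one{2^{-k-2}<\diam\le2^{-k-1}}$. The function $s\mapsto\mathcal E_b(f_{k,s})$ is analytic for $\re s>0$, with $L^1$ norm $\preceq2^{-k(\re s+b-2)}$. By the mean value inequality, the sum over $k$ converges a.s.\ locally uniformly on $\{\re s>2-b\}$. So, up to a function analytic in that half-plane, $\zeta(s)$ equals
\[
\int_0^b\frac{\varphi(s,a)}{s+a-2}\,da,\qquad\varphi(s,a)=\wt\Phi(a)\,\Q\big[\ell^s(2\diam)^{2-a-s}\big].
\]
This integral is analytic in $\{\re s>0\}-[2-b,2]$. In the disk $|s-2|<1$, replacing $\varphi(s,a)$ by $\varphi(s,2-s)$ changes it by an analytic function, and the result is
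\[
\wt\Phi(2-s)\,\Q[\ell^s]\,\big(\log(s-2+b)-\log(s-2)\big).
\]
Letting $b$ increase to $1$ completes the proof.
\end{proof}

\section{Estimates on local functionals of the path}\label{sec:local}

The goal of this section is Proposition \ref{prop:expand}, which expands the integral over the plane of a local functional of $W([0,\tau])$.

We first fix some constants. Start a Brownian motion on $\partial\DD$ and stop it on $\partial B(2)$. By the support theorem, it has probability at least some $c_0\in(0,1)$ of cutting $\DD$ into parts which all have diameter less than $1/4$. Put $\theta=(1-c_0)^{1/3}$ and $\theta_1=(1+\theta)/2$. Choose $R\ge4$ so large that
\begin{equation}\label{eq:const}
\theta_2:=\frac{\theta_1}{p_0-(1-p_0)\theta_1}\in(0,1),\qquad\text{where }p_0=1-2/R,
\end{equation}
and let $\rho=\log R$.

A {\bf visit} is a path from $\ol\DD$ up to its first exit from $B(R)$. Let $T$ be its duration. Cut the visit each time it has moved distance $1/100$ from the previous cut, and let $V\ge1$ be the number of pieces. For a finite list of visits, $n$ denotes its length, and $N$ denotes the sum of $T+V$ over the list. For a Brownian visit, $T+V$ has an exponential tail, uniformly in the starting point.

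Let $z\in\CC$ and $\ep\in(0,1]$. Consider the successive time intervals which begin when $W$ is in $\ol B(z,\ep)$ and end when it next leaves $B(z,R\ep)$. The restrictions of $(W-z)/\ep$ to those intervals which begin before $\tau$, with time divided by $\ep^2$, form a list of visits $\omega_z$. We write $n_z=n(z,\ep)$ and $N_z$ for its values of $n$ and $N$. We call $z$ {\bf regular} if $|z|>\ep$ and $\tau$ lies in none of the intervals. All other points lie in $\ol B(\ep)\cup\ol B(W(\tau),R\ep)$.

From distance $r>\ep$, the disk $\ol B(z,\ep)$ is hit before $\tau$ with probability $K_0(\sqrt2r)/K_0(\sqrt2\ep)$, where $K_0$ is the modified Bessel function. For $r=R\ep$ this is at most $1-\rho/(L+C)$. Together with the exponential tail of $T+V$, this gives, for $t\ge0$,
\begin{equation}\label{eq:tails}
\bP[n_z>t]\preceq e^{-|z|-\rho t/(L+C)},\qquad\bP[N_z>t]\preceq e^{-c|z|-ct/L}.
\end{equation}

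Let $\sigma$ be the uniform law on $\partial\DD$. Brownian motion started from $y\in\partial B(R)$ hits $\partial\DD$ with density $k(y,x)=(R^2-1)/|y-x|^2\ge p_0$ with respect to $\sigma$.

\begin{Definition}\label{def:run}
A {\bf run} is the following random list of Brownian visits. The first visit starts from a point with law $\sigma$. After a visit which ends at $y$, the run stops with probability $p_0$. Otherwise the next visit starts from a point with density $(k(y,\cdot)-p_0)/(1-p_0)$. For $J\ge0$, let $P_J$ be the law of the concatenation of $J$ independent runs, and let $E_J$ be the corresponding expectation.

A {\bf functional} is a measurable function $G$ of a list, which vanishes on the empty list. It is {\bf centered} if it is integrable with mean zero under every $P_J$. A jointly measurable random field $(Y_z)$ {\bf realizes} $G$ at scale $\ep$ if $Y_z=G(\omega_z)$ whenever $z$ is regular, and $Y_z=0$ whenever $n_z=0$.
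\end{Definition}

The next estimate is the source of the square-root error.

\begin{Proposition}\label{prop:cancel}
Let $m$ be a positive even integer, $q>m$ and $\eta>0$. If $(Y_z)$ realizes a centered functional $G$ at scale $\ep$, then
\[
\Big\|\int_\CC Y_z\,dz\Big\|_m\preceq\ep^{1-\eta}\sup_z\|Y_z\|_q.
\]
\end{Proposition}

\begin{proof}
We may assume that $G$ is real and that the supremum is $1$. By H\"older's inequality and \eqref{eq:tails}, $\|Y_z\|_m\preceq e^{-c|z|}$, so we may also assume that $\ep$ is small. The points which are not regular cover an area $\preceq\ep^2$. By H\"older's inequality their contribution to the integral has $m$th moment $\preceq\ep^{2(m-1)}\le\ep^m$. We therefore set $Y_z=0$ at those points.

\step1 Fix $z_1,\dots,z_m$, and let $d_i=\min(1,|z_i|,\min_{j\ne i}|z_i-z_j|)$ and $r_i=d_i/3$. Call $i$ isolated if $d_i\ge\ep^{1-\eta}$. For isolated $i$, a passage at $z_i$ is a piece of $W$ which begins on hitting $\partial B(z_i,r_i/2)$ and ends on hitting $\partial B(z_i,r_i)$ or at time $\tau$. Its outcome is its exit point in the first case, and the symbol $\dagger$ in the second.

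Let $\mathcal F$ be generated by the outcomes and by the pieces of $W|_{[0,\tau]}$ outside all passages, each with its own clock. Given $\mathcal F$, the passages are independent, and each is conditioned only on its starting point and its outcome. If $j$ is not isolated, then $\ol B(z_j,R\ep)$ meets no passage, so $Y_{z_j}$ is $\mathcal F$-measurable.

Let $i$ be isolated. Let $\fm$ be the conditional law of $\omega_{z_i}$ given $\mathcal F$, restricted to the event that $z_i$ is regular. We apply Lemma \ref{lem:passage} to each passage and concatenate. Since $N$ is additive, we obtain a non-negative linear combination $\fm^*$ of the laws $P_J$ such that
\[
e^{-\delta_iN}\fm\le\fm^*\le e^{\delta_iN}\fm,\qquad\delta_i\preceq L\ep/d_i\le L\ep^\eta.
\]
As $G$ is centered, $\int G\,d\fm^*=0$. Hence
\begin{equation}\label{eq:cond}
\Big|\int G\,d\fm\Big|\le\delta_i\int|G|\,Ne^{\delta_iN}\,d\fm.
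\end{equation}
By \eqref{eq:tails}, every fixed $L^p$ norm of $N_z\exp(CL\ep^\eta N_z)$ is $\preceq Le^{-c|z|}$ when $\ep$ is small. This shows that $G$ is a.s.\ integrable under $\fm^*$, as we have just used. Conditional independence, \eqref{eq:cond} and H\"older's inequality now give
\begin{equation}\label{eq:prod}
\Big|\E\prod_{i=1}^mY_{z_i}\Big|\preceq\prod_{i\text{ isolated}}\delta_i\;\prod_{i=1}^mLe^{-c|z_i|}\preceq(L^2\ep^{-\eta})^m\prod_{i=1}^m\frac{\ep\,e^{-c|z_i|}}{d_i+\ep}.
\end{equation}

\step2 To integrate \eqref{eq:prod}, use
\[
\frac\ep{d_i+\ep}\le\Big(\ep+\frac\ep{|z_i|}\Big)+\sum_{j\ne i}\frac\ep{|z_i-z_j|+\ep}
\]
and expand the product. In each term, every index $i$ points to at most one other index $j$. We successively integrate out variables to which no remaining index points, and gain a factor $O(\ep)$ each time. What remains is a union of disjoint cycles.

A cycle of length $l\ge2$ contributes the trace of the $l$th power of the kernel $\ep\,e^{-c(|z|+|z'|)/2}/(|z-z'|+\ep)$. This kernel has Hilbert--Schmidt norm $\preceq\ep L^{1/2}$, so the trace is $\preceq(\ep L^{1/2})^l$. Altogether $\|\int Y_z\,dz\|_m\preceq L^3\ep^{1-\eta}$, which suffices since $\eta$ is arbitrary.
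\end{proof}

Let $\mathrm L^{(1)}_j$ be the generalized Laguerre polynomials. Put $\Lambda_0=0$ and, for $n\ge1$,
\[
\Lambda_n(a)=\rho\,\mathrm L^{(1)}_{n-1}(\rho a)=\rho\sum_{j=0}^{n-1}\binom n{j+1}\frac{(-\rho a)^j}{j!}.
\]
Termwise integration gives
\begin{equation}\label{eq:laplace}
\int_0^\infty e^{-at}\Lambda_n(a)\,da=1-(1-\rho/t)^n,\qquad\re t>0.
\end{equation}
Define the random polynomial $X_\ep(a)=\int_\CC\Lambda_{n(z,\ep)}(a)\,dz$.

\begin{Lemma}\label{lem:M}
There is a random analytic function $M$ on $\DD$, with $M(0)=\pi\tau$, such that for all $b\in(0,1)$ and $m\ge1$,
\[
\|X_\ep(a)-\ep^aM(a)\|_m\preceq\ep^b\quad(0\le a\le b),\qquad\|X_\ep(a)\|_m\preceq e^{\rho a/2}\ep^b\quad(a\ge b).
\]
\end{Lemma}

\begin{proof}
Let $d\in[0,1]$. For a list of visits, let $n'$ be the total number of crossings from $\partial B(e^{-d})$ to $\partial B(Re^{-d})$. A Brownian visit from $\partial\DD$ makes a first such crossing with probability $\rho/(\rho+d)$, and each further one with probability $d/(\rho+d)$. So for a single visit the mean of $(1-\rho/t)^{n'}$ is $1-\rho/(t+d)$, for $t>\rho$.

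Under $P_J$, given $n$, the radial parts of the visits are i.i.d. By \eqref{eq:laplace} and uniqueness of Laplace transforms,
\[
E_J[\Lambda_{n'}(a)\,|\,n]=e^{-ad}\Lambda_n(a).
\]
This holds first for $a\ge0$ and then, by analyticity, for all complex $a$. The integrability needed here comes from Lemma \ref{lem:laguerre}. Thus $\Lambda_{n'}(a)-e^{-ad}\Lambda_n(a)$ is centered, and it is realized by $\Lambda_{n(z,\ep e^{-d})}(a)-e^{-ad}\Lambda_{n(z,\ep)}(a)$.

For $a\in\DD$ put $\beta=|a|-\re a$. The maximum over $n$ of $q\sqrt{2\rho\beta n}-\rho n/(L+C)$ is at most $q^2\beta(L+C)/2$. Hence Lemma \ref{lem:laguerre} and \eqref{eq:tails} give $\|\Lambda_{n_z}(a)\|_q\preceq\ep^{-q\beta/2-\eta}$. We apply Proposition \ref{prop:cancel} with $m=2$ and $q$ close to $2$. For every $\eta>0$ we get, uniformly in $a\in\DD$,
\[
\big\|(\ep/e)^{-a}X_{\ep/e}(a)-\ep^{-a}X_\ep(a)\big\|_2\preceq\ep^{1-|a|-\eta}.
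\]
By the mean value inequality, $e^{aj}X_{e^{-j}}(a)$ converges a.s.\ as $j\to\infty$, locally uniformly in $\DD$. We call the limit $M(a)$.

For $a\ge0$ we have $|\Lambda_n(a)|\le\rho ne^{\rho a/2}$. So for every $m$, Proposition \ref{prop:cancel} gives
\[
\|X_{\ep e^{-d}}(a)-e^{-ad}X_\ep(a)\|_m\preceq e^{\rho a/2}\ep^{(1+b)/2}.
\]
Iterating this over the scales below $\ep$ proves the first estimate of the lemma. Iterating it from scale $1$ down to $\ep$, and using $\|X_1(a)\|_m\preceq e^{\rho a/2}$, proves the second.

Finally, a Brownian visit from $\partial\DD$ spends expected time $\rho$ in $\DD$. So $\Lambda_n(0)=\rho n$ minus the total time in $\DD$ is centered. The corresponding integral over $z$ is $X_\ep(0)-\pi\tau$, and hence $M(0)=\pi\tau$.
\end{proof}

We call a functional {\bf tame}, with constant $A$, if $|G|\le AN$ and $|E_JG|\le A\theta^J$ for all $J$. For such $G$ define the entire function
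\begin{equation}\label{eq:c}
c_G(a)=-\frac1{2\pi i}\oint_{|s|=\theta_1}e^{-at(s)}\,\Gamma(s)\,ds,\qquad\Gamma(s)=\sum_{J\ge1}\frac{E_JG}{s^{J+1}},\qquad t(s)=\rho+\frac{\rho s}{p_0(1-s)}.
\end{equation}
Taking residues, we find
\begin{equation}\label{eq:c0}
c_G(0)=0,\qquad c_G'(0)=\frac\rho{p_0}\sum_{J\ge1}E_JG.
\end{equation}

\begin{Lemma}\label{lem:transfer}
Let $G$ be tame with constant $A$. Then $|c_G(a)|\preceq Ae^{-\rho a/(1+\theta_2)}$ for $a\ge0$. The function $h(n)=\int_0^\infty c_G(a)\Lambda_n(a)\,da$ satisfies $|h|\preceq A$, and $G-h(n)$ is centered.
\end{Lemma}

\begin{proof}
Let $u(s)=s/(p_0+(1-p_0)s)$, so that $t(s)=\rho/(1-u(s))$. On the circle $|s|=\theta_1$ we have $|\Gamma|\preceq A$ and, by \eqref{eq:const}, $|u|\le\theta_2$. Hence $\re t\ge\rho/(1+\theta_2)$ there, which gives the first claim. By \eqref{eq:laplace} and $\oint\Gamma=0$,
\[
h(n)=\frac1{2\pi i}\oint_{|s|=\theta_1}u(s)^n\,\Gamma(s)\,ds,
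\]
so $|h|\preceq A$. The length of a run is geometric, with generating function $p_0u/(1-(1-p_0)u)$. At $u=u(s)$ this equals $s$. Therefore $E_J[u(s)^n]=s^J$, and $E_J[h(n)]=E_JG$.
\end{proof}

\begin{Proposition}\label{prop:expand}
Let $G$ be tame with constant $A$, and let $(Y_z)$ realize $G$ at scale $\ep$, with $|Y_z|\le AN_z$. For all $b\in(0,1)$ and $m\ge1$,
\[
\Big\|\int_\CC Y_z\,dz-\int_0^bc_G(a)\,\ep^aM(a)\,da\Big\|_m\preceq A\ep^b.
\]
\end{Proposition}

\begin{proof}
By Lemma \ref{lem:transfer} and Proposition \ref{prop:cancel}, we may replace $\int Y_z\,dz$ by $\int h(n_z)\,dz=\int_0^\infty c_G(a)X_\ep(a)\,da$. Now apply Lemma \ref{lem:M}. The function $|c_G(a)|e^{\rho a/2}$ has integral $\preceq A$ because $\theta_2<1$.
\end{proof}

\section{Estimates on the shape of Brownian components}\label{sec:shape}

We now compute $c_G$ for functionals which count components, and prove Proposition \ref{prop:scale}. Let
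\[
\CH_0=\{H\in\CH:\ol H\subset\DD,\ \diam H\ge1/4\}.
\]
Let $f$ be a bounded measurable function supported on $\CH_0$. For a list of visits, let $G_f$ be the sum of $f(H)$ over those components $H$ of the complement of the union of the visits which belong to $\CH_0$.

\begin{Lemma}\label{lem:tame}
The functional $G_f$ is tame, with constant $\preceq\sup|f|$.
\end{Lemma}

\begin{proof}
Lemma \ref{lem:count} gives $|G_f|\preceq N\sup|f|$. By the definition of $c_0$, each run independently has probability at least $c_0$ of ruling out all components in $\CH_0$. By the Cauchy--Schwarz inequality, $|E_JG_f|\preceq J(1-c_0)^{J/2}\sup|f|\preceq\theta^J\sup|f|$.
\end{proof}

Write $c_f=c_{G_f}$. Each map $f\mapsto E_JG_f$ is a measure on $\CH_0$ of mass $\preceq\theta^J$. So by \eqref{eq:c}, for real $a$ the map $f\mapsto c_f(a)$ is a finite signed measure on $\CH_0$.

A {\bf hull} is a compact connected set with more than one point and connected complement. An {\bf exterior map} is a conformal map $\phi:\CC-K\to\CC-K'$ with $\phi(\infty)=\infty$, where $K$ and $K'$ are hulls. It induces a bijection $H\mapsto K'\cup\phi(H-K)$ from $\{K\subset H\}$ to $\{K'\subset H\}$, which we also call $\phi$. This bijection multiplies capacities by $|\phi'(\infty)|=\cp K'/\cp K$. A measure on $\CH$ is {\bf invariant} if it is preserved by all these bijections. The measure $\mu$ is invariant, since $\CC-K$ and $\CC-K'$ are planar domains. The following is a variant of \citet[Proposition 3]{werner08} in which the domains need not be Jordan domains.

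\begin{Lemma}\label{lem:unique}
Every invariant measure $\nu$ on $\CH$ with $\nu(\CH_0)<\infty$ is a multiple of $\mu$.
\end{Lemma}

\begin{proof}
Affine maps $z\mapsto\alpha z+\beta$ are exterior maps for every $K$, so they preserve $\nu$. In particular, the domains in a bounded set with diameter bounded below have finite mass. By invariance,
\[
F(t)=\nu(K\subset H,\ \cp H\le e^t\cp K)
\]
does not depend on the hull $K$, and scale invariance gives $F(t)\le C_\nu(1+t)$ for $t\ge0$. For hulls $K\subset K'$ and $d=\log(\cp K'/\cp K)$, monotone convergence gives
\[
\nu(K\subset H,\ K'\not\subset H)=\lim_{t\to\infty}\big(F(t+d)-F(t)\big).
\]
The limit is a finite, non-negative and additive function of $d$. It therefore equals $c_\nu d$ for a constant $c_\nu$.

It remains to see that $c_\nu$ determines $\nu$. Fix closed disks $K_0\subset K_1$, and restrict $\nu$ to $\{K_0\subset H,\ K_1\not\subset H\}$, which has finite mass. The events $\{K\subset H\}$, for hulls $K\supset K_0$, generate the $\sigma$-algebra on this set. They are closed under intersection, because $H$ is simply connected, and their masses are $c_\nu\log(\cp(K\cup K_1)/\cp K)$. So the restriction is determined by $c_\nu$. Countably many such sets cover $\CH$.
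\end{proof}

\begin{Lemma}\label{lem:identify}
There is an entire function $\kappa$, with $\kappa(0)=0$ and $\kappa'(0)>0$, such that for all real $a$ and all bounded measurable $f$ supported on $\CH_0$,
\[
c_f(a)=\kappa(a)\int f(H)\,(\cp H)^a\,\mu(dH).
\]
\end{Lemma}

\begin{proof}
Start a Brownian motion uniformly on $\partial B(r/2)$, and stop it on $\partial B(r)$. For a function $f$ on $\CH$, let $I_r(f)$ be the expected sum of $f$ over the bounded components of the complement of its path. We say that an entire function $g$ is the {\bf symbol} of $f$ if
\[
I_r(f)=\int_0^{1/2}g(a)\,r^{-a}\,da+O(r^{-1/2})\qquad\text{as }r\to\infty.
\]
There is at most one symbol, since the expansion of the right side in powers of $1/\log r$ determines the Taylor coefficients of $g$.

\step1 Let $f$ be supported on $\CH_0$, and consider the list of visits of this path to $\ol\DD$. Its value of $N$ has an exponential tail on the scale $\log r$. We use Lemma \ref{lem:passage} without killing, as in \eqref{eq:cond}, for the centered functional $G_f-h(n)$ of Lemma \ref{lem:transfer}. This gives $I_r(f)=\E[h(n)]+O(r^{-1/2})$.

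There is a first visit with probability $\log2/\log r$, and each visit is the last with probability $\rho/\log r$. Hence
\[
\E[1-(1-\rho/t)^n]=\frac{\log2}{t+\log r-\rho},
\]
and \eqref{eq:laplace} gives $\E[\Lambda_n(a)]=(R/r)^a\log2$. So $f$ has the symbol $R^ac_f(a)\log2$.

\step2 Call $f$ admissible for a hull $K$ if it is bounded, measurable, and supported on $\{K\subset H\subset B(r_0)\}$ for some $r_0$. At most one component contributes to the sum of such an $f$. Let $\phi:\CC-K\to\CC-K'$ be an exterior map, and let $f$ be admissible for $K'$. We claim that
\begin{equation}\label{eq:cov}
I_r(f\circ\phi)=I_{|\phi'(\infty)|r}(f)+O(1/r).
\end{equation}

By scaling and rotation we may assume that $\phi(z)=z+O(1)$ at infinity. By conformal invariance, $I_r(f\circ\phi)$ is the expected sum of $f$ for a Brownian motion started from $\phi(x)$, with $x$ uniform on $\partial B(r/2)$, and stopped on $\phi(\partial B(r))$. Paths which hit $K$, respectively $K'$, contribute zero.

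The two motions from $x$ and $\phi(x)$ can be coupled by reflection so that they meet before moving distance $r/8$, except with probability $O(1/r)$. The two stopping curves are within distance $O(1)$ of each other, so the chance of entering $B(r/4)$ between the two stopping times is also $O(1/r)$. Outside these events the two paths have the same trace in $B(r/4)$. This proves \eqref{eq:cov}.

\step3 By \eqref{eq:cov}, if an admissible $f$ has the symbol $g(a)$, then $f\circ\phi$ has the symbol $|\phi'(\infty)|^{-a}g(a)$. Each set $\{K\subset H\subset B(r_0)\}$ is covered by finitely many affine images of $\CH_0$. So by Step 1 every admissible $f$ has a symbol, and for fixed real $a$ the value of the symbol is the integral of $f$ against a finite signed measure on that set.

By uniqueness of symbols, these signed measures agree on overlaps. Their positive parts therefore patch together to a measure on $\CH$, and so do their negative parts. After multiplication by $(\cp H)^{-a}$, both measures are invariant and finite on $\CH_0$. Lemma \ref{lem:unique} now gives the stated formula, for some real number $\kappa(a)$.

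Taking $f_a=(\cp H)^{-a}\one{H\in\CH_0}$, we get $\kappa(a)=c_{f_a}(a)/\mu(\CH_0)$, which is entire by \eqref{eq:c}. A single run has positive probability of enclosing a component in $\CH_0$. Hence \eqref{eq:c0} gives $\kappa(0)=0$ and $\kappa'(0)>0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:scale}]
Put $\wt\Phi=\kappa M$, so that $\wt\Phi(0)=0$ and $\wt\Phi'(0)=\pi\kappa'(0)\tau$. Given $f$, let $f_0(H)=\frac4\pi f(\ep H)$ if the centroid of $H$ lies in $B(1/2)$, and $f_0(H)=0$ otherwise. Then $f_0$ is supported on $\CH_0$. The field
\[
Y_z=\sum_if_0\big((\wt A(i)-z)/\ep\big)
\]
realizes $G_{f_0}$ at scale $\ep$, and $|Y_z|\preceq N_z\sup|f|$ by Lemma \ref{lem:count}. Moreover $\int Y_z\,dz=\ep^2\sum_if(\wt A(i))$. By Lemma \ref{lem:identify} and \eqref{eq:mu},
\[
c_{f_0}(a)=\kappa(a)\,\ep^{2-a}\int_0^\infty\Q[f(\la S)]\,\la^{a-3}\,d\la.
\]
The result follows from Proposition \ref{prop:expand} upon dividing by $\ep^2$.
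\end{proof}

\section{Estimates on the fluctuations of the zeta function}\label{sec:boundary}

In this section we prove Theorem \ref{thm:zeta}(ii). We will find about $\ep^{-2}$ places where the path can be modified independently, each modification changing $\zeta(s)$ by about $\ep^s$. For $\re s<1$ the sum of these changes cannot stay bounded.

We use the following form of the Littlewood--Offord lemma, due to \citet{erdos}. If $l$ real numbers have absolute value at least $\delta$, then the sum of a uniformly random subset of them lies in a given open interval of length $\delta$ with probability $\preceq l^{-1/2}$.

\begin{proof}[Proof of Theorem \ref{thm:zeta}(ii)]
We work with $W([0,\tau])$. Fix an open disk $D$ centered on the line $\re s=1$ and disjoint from the real axis. Consider the vector space of formal series $\sum_j\alpha_jx_j^s$, where the $x_j>0$ are distinct and only finitely many exceed any positive number. Let $\CV$ be the subspace of series which converge absolutely for $\re s>2$ and continue analytically to $\Omega\cup D$. It is enough to prove $\bP[\zeta\in\CV]=0$, since countably many disks suffice and the set of singular points is closed. In this proof constants may depend on $D$ and $\ell$.

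\step1 We first describe the local modification. Let $\omega$ be a Brownian motion started uniformly on $\partial B(4)$ and stopped on $\partial B(8)$. If it hits $\partial B(1)$, its {\bf core} is the piece from the first such hit to the next hit of $\partial B(2)$. Let $\omega'$ be obtained by resampling the core given its endpoints.

Let $\mathcal C$ be the event that the core exists, and that the path before the core contains a closed curve in $\{2<|z|<3\}$ which surrounds $B(2)$. On $\mathcal C$, let $\Delta(s)$ be the sum of $\ell(H)^s$ over the complementary components $H\subset B(3)$ of $\omega'$, minus the same sum for $\omega$.

By the support theorem, with positive probability $\mathcal C$ occurs, $\omega$ avoids $B(1/2)$, and $\omega'$ cuts $B(3)$ into parts of diameter less than $1/2$. Then $\Delta\ne0$, because only $\omega$ has a component of size at least $1/2$. A non-zero element of $\CV$ has countably many zeros in $D$. So by Fubini's theorem there are $s_0\in D$ with $\re s_0<1$, and $c_1>0$, such that the event
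\[
\mathcal C'=\mathcal C\cap\{\Delta\notin\CV\text{ or }|\Delta(s_0)|\ge c_1\}
\]
has positive probability.

\step2 Call $v\in4\ep{\bf Z}^2$ {\bf single} if $|v|>32R\ep$, and $W|_{[0,\tau]}$ hits $\ol B(v,8\ep)$, then reaches $\partial B(v,32R\ep)$, and does not return to $\ol B(v,8\ep)$ afterwards. We call the piece between these two hitting times the crossing at $v$.

Let $G$ be the indicator that a list consists of exactly one visit, and that this visit hits $\ol B(1/4)$. Then $E_1G>0$ and $E_JG=0$ for $J\ne1$, so $G$ is tame and $c_G'(0)>0$. Work at scale $16\ep$, and let $Z$ be the set of regular points $z$ with $G(\omega_z)=1$. By Proposition \ref{prop:expand}, $L^2$ times the area of $Z$ converges in probability to $c_G'(0)\pi\tau>0$.

If $z\in Z$ and $v$ is a nearest lattice point, then
\[
\ol B(z,4\ep)\subset\ol B(v,8\ep)\subset B(z,16\ep),\qquad B(z,16R\ep)\subset B(v,32R\ep).
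\]
So $v$ is single, unless it is within distance $32R\ep$ of $0$ or $W(\tau)$. Split the lattice into a bounded number of classes, such that the disks $\ol B(v,32R\ep)$ in each class are disjoint. Let $\mathcal B_j$ be the event that class $j$ contains at least $\ep^{-2}L^{-3}$ single points. We have shown that $\bP[\bigcup_j\mathcal B_j]\to1$ as $\ep\to0$.

\step3 Fix a class $j$. Given the path outside the crossings at its single points, these crossings are independent. Each is a Brownian path conditioned on its endpoints and on not being killed. At each single $v$, consider the portion of the crossing from its first hit of $\partial B(v,4\ep)$ to its next hit of $\partial B(v,8\ep)$. If this portion exists and has a core (after rescaling), sample an independent second core from the conditional law of the first one given the rest of the path.

Call $v$ {\bf selected} if the rescaled portion and the second core satisfy $\mathcal C'$, and the crossing does not return to $\ol B(v,4\ep)$ after the portion. Write $\Delta_v$ for the corresponding series.

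The density of the hitting point of $\partial B(v,4\ep)$ is bounded below. So is the density, from $\partial B(v,8\ep)$, of exiting at the prescribed point without returning to $\ol B(v,4\ep)$. Killing weights the portion and the second core by at least $e^{-T}$, where $T$ is their total rescaled duration. So the single points are selected independently, with conditional probabilities bounded below uniformly in $\ep$. Hence on $\mathcal B_j$, except with probability $o(1)$, at least $c\ep^{-2}L^{-3}$ points are selected.

Now let $\xi_v$ be independent fair bits, and exchange the two cores at each selected $v$ with $\xi_v=1$. The two cores are conditionally i.i.d., and exchanges alter neither the selected set nor the event $\mathcal B_j$. So the new path has the law of $W|_{[0,\tau]}$, jointly with $\mathcal B_j$. By the definition of $\mathcal C$, an exchange at $v$ affects only components contained in $B(v,3\ep)$. The zeta function of the new path is therefore
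\begin{equation}\label{eq:hybrid}
\zeta^\xi(s)=\zeta(s)+\sum_{v\text{ selected}}\xi_v\,\ep^s\Delta_v(s).
\end{equation}

\step4 Condition on everything except the bits. Evaluation at $s_0$ is a linear form on $\CV$. Extend it to a linear form $\chi$ on the span of $\CV$, $\zeta$ and the finitely many series $\ep^s\Delta_v$. By adding a large multiple of a generic form which vanishes on $\CV$, we can ensure that
\[
|\chi(\ep^s\Delta_v)|\ge c_1\ep^{\re s_0}\qquad\text{for all selected }v.
\]
Either the real parts or the imaginary parts of at least half of these numbers have absolute value at least $\frac12c_1\ep^{\re s_0}$. By \eqref{eq:hybrid} and the Littlewood--Offord lemma, for every $K>0$,
\[
\bP\big[\zeta\in\CV,\ |\zeta(s_0)|\le K,\ \mathcal B_j\big]\preceq o(1)+(1+K\ep^{-\re s_0})\,\ep L^{3/2}.
\]
The right side tends to zero because $\re s_0<1$. We sum over $j$, let $\ep\to0$, and then let $K\to\infty$. This gives $\bP[\zeta\in\CV]=0$.
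\end{proof}

\appendix
\section{Basic estimates}

The first part of the appendix compares the visits made during one passage with independent runs. The second part contains two deterministic bounds.

\subsection*{Estimates for the visits made during one passage}

\begin{Lemma}\label{lem:passage}
There is a constant $C$ such that the following holds whenever $C\ep\le r\le1$. Start $W$ at a point $x$ with $|x|=r/2$, and stop it at $S=\tau\wedge\inf\{t:|W(t)|=r\}$. Let the outcome be $W(S)$ if $S<\tau$, and $\dagger$ otherwise. Condition on the outcome, and let $\fm$ be the law of the list of rescaled visits to $\ol B(\ep)$ before $S$, restricted to the event that $S$ does not fall within a visit. Then there is a non-negative linear combination $\fm^*=\sum_{J\ge0}\beta_JP_J$ such that
\[
e^{-\delta N}\fm\le\fm^*\le e^{\delta N}\fm,\qquad\delta=C\,\frac\ep r\log\frac r\ep.
\]
The same holds with $\tau=\infty$, for all $r\ge C\ep$.
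\end{Lemma}

\begin{proof}
We treat the case with killing; the other is the same with the terms involving $\tau$ omitted. All densities on circles are taken with respect to the uniform law. Let $U$ be the hitting time of $\ol B(\ep)$, and put $\delta_0=(\ep/r)\log(r/\ep)$.

Fix the outcome. Let $g(v)$ be its density for a start at $v$, or its probability if the outcome is $\dagger$. Let $g_0(v)$ be the same quantity on the event $S<U$. Let $\wt k(v,\cdot)$ be the density of $W(U)$ on the event $U<S$.

Take as reference measure the law of $n\ge1$ independent Brownian visits with uniform starting points. Write $x_i\in\partial B(\ep)$ and $y_i\in\partial B(R\ep)$ for their endpoints before rescaling, and $T_i$ for their rescaled durations. By the strong Markov property, on lists of length $n$ the measure $\fm$ has density
\begin{equation}\label{eq:density}
\wt k(x,x_1)\,\prod_{i=2}^n\wt k(y_{i-1},x_i)\;\frac{g_0(y_n)}{g(x)}\;\exp\Big(-\ep^2\sum_{i=1}^nT_i\Big).
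\end{equation}

\step1 For $|v|>\ep=|x'|$, the hitting density without stopping is $k(v,x')=(|v|^2-\ep^2)/|v-x'|^2$, and $|k(v,x')-1|\le2\ep/|v-x'|$. For $|v|=R\ep$ this is the kernel of Definition \ref{def:run}, rescaled. We have $\E_v[|W(S)-x'|^{-1}]\le2/r+\E_v[|W(\tau)-x'|^{-1}]\preceq1/r$. So the strong Markov property at $S$ gives
\[
\wt k(v,x')=k(v,x')-\E_v[k(W(S),x');\,S<U]=k(v,x')-\bP_v[S<U]+O(\ep/r).
\]
For $|v|=R\ep$, the number $p=\bP_v[S<U]$ does not depend on $v$, and $p\le1/4$ if $r/\ep$ is large. As $k\ge p_0\ge1/2$, we get
\[
\wt k(y_{i-1},x_i)=(k(y_{i-1},x_i)-p)(1+O(\delta_0)).
\]

Conditioned Brownian motion in a subdomain of $B(r)$ has expected lifetime $\preceq r^2\le1$ \citep{cm}. By Jensen's inequality, killing therefore changes exit probabilities and densities only by a bounded factor. In particular $1/\bP_x[U<S]\preceq\log(r/\ep)$, and hence
\[
\wt k(x,x_1)=\bP_x[U<S]\,(1+O(\delta_0)).
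\]

\step2 For $|v|\le r/2$ we have $g(v)\asymp1$ if the outcome is a point of $\partial B(r)$, and $g(v)\asymp r^2$ if it is $\dagger$. Let $|y|=|y'|=R\ep$. From $y$, the path reaches $\partial B(r/2)$ before $U\wedge\tau$ with probability at least $c/\log(r/\ep)$. So $g_0(y)\ge c\,g(x)/\log(r/\ep)$.

Consider the line through the origin in which $y$ and $y'$ are mirror images. Paths which hit this line before $U\wedge\tau$ and before leaving $B(r/2)$ contribute equally to $g_0(y)$ and $g_0(y')$. The probability of reaching $\partial B(r/2)$ before the line is $\preceq\ep/r$. The probability of being killed before reaching either is at most the expected exit time of the half-disk, which is $\preceq\ep r$, and this matters only for the outcome $\dagger$. In all cases $|g_0(y)-g_0(y')|\preceq(\ep/r)g(x)$. So $g_0$ is constant on $\partial B(R\ep)$ up to a factor $1+O(\delta_0)$.

\step3 Since $\ep^2\le\delta_0$, the density \eqref{eq:density} is within a factor $e^{C\delta_0N}$ of
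\[
\beta\prod_{i=2}^n(k(y_{i-1},x_i)-p),
\]
where $\beta>0$ depends neither on $n$ nor on the list. Write $k-p=(k-p_0)+(p_0-p)$ and expand the product. The measure on non-empty lists with this density is $\beta\sum_{J\ge1}(p_0-p)^{J-1}p_0^{-J}P_J$. We obtain $\fm^*$ by adding the mass which $\fm$ gives to the empty list.
\end{proof}

\subsection*{Estimates for Laguerre polynomials and for the number of components}

\begin{Lemma}\label{lem:laguerre}
Let $n\ge1$. For $a\ge0$ we have $|\Lambda_n(a)|\le\rho ne^{\rho a/2}$. Uniformly for $a$ in a bounded subset of $\CC$,
\[
|\Lambda_n(a)|\preceq n^2\exp\sqrt{2\rho n(|a|-\re a)}.
\]
\end{Lemma}

\begin{proof}
The first bound is the classical inequality $|\mathrm L^{(1)}_{n-1}(x)|\le ne^{x/2}$ for $x\ge0$ \citep[22.14.13]{as}. For the second, recall that $\mathrm L^{(1)}_{n-1}(x)$ is the coefficient of $u^{n-1}$ in $(1-u)^{-2}\exp(-xu/(1-u))$. For $|u|=e^{-t}$ with $t>0$ bounded, $u/(1-u)$ lies on a circle whose center and radius are both $1/(2t)+O(1)$. Put $y=\sqrt{(|x|-\re x)/2}$. Cauchy's estimate bounds the coefficient by a constant times $t^{-2}\exp(nt+y^2/t)$. Take $t=\max(y/\sqrt n,1/n)$.
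\end{proof}

\begin{Lemma}\label{lem:count}
Let $F\subset\CC$ be closed, and suppose that $F\cap\DD$ is covered by $l$ connected subsets of $F$, each of diameter at most $1/50$. Then the number of components of $\CC-F$ which belong to $\CH_0$ is $\preceq l$.
\end{Lemma}

\begin{proof}
If $l=0$ there are no such components. Otherwise, cover $\DD$ by a fixed finite family of disks $B(v,1/100)$. Every component in $\CH_0$ crosses one of the annuli $\{1/100\le|z-v|\le1/10\}$. Suppose that $j\ge2$ of them cross the same annulus, and choose a simple crossing arc in each. These arcs cut the annulus into $j$ sectors.

In each sector, some arc of $\partial B(v,1/20)$ joins the two sides. The sides lie in different components, so this arc contains a boundary point of one of them, which belongs to $F\cap\DD$. A set of the covering which contains that point stays inside the annulus and avoids the crossing arcs. It is therefore contained in the sector. Different sectors give different sets, so $j\le l$.
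\end{proof}

\end{document}
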